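\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{prg}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{exa}[lma]{Example}
\newtheorem{qst}[lma]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\UHF}{\mathcal{Q}}
\newcommand{\Ca}{\mathrm{C}^*}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Lsc}{Lsc}

\begin{document}
\title{An Effros--Handelman--Shen theorem for rational Cuntz semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cuntz semigroup, range problem, stable rank one, finite-set comparison}

\begin{abstract}
We determine the range of the Cuntz semigroup on the separable, unital $\Ca$-algebras of stable rank one that absorb the universal UHF-algebra, with no restriction on the ideal lattice. It consists of the countably based, unperforated, divisible $\Cu$-semigroups with a compact order unit that satisfy (O5), weak cancellation and Riesz interpolation. Each of them is realized by an inductive limit of one-dimensional noncommutative CW-complexes. The isomorphism is obtained as a limit, for finite-set comparison, of maps defined on finite pieces of the semigroup.
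\end{abstract}

\maketitle

\section{Introduction}

Effros, Handelman and Shen \cite{EHS} described the ordered $K_0$-groups of AF-algebras by two intrinsic conditions, unperforation and Riesz interpolation. Their proof rests on Shen's criterion \cite{Sh}, and consists in imposing the relations of a given group, one at a time, on a sequence of simplicial groups.

Beyond real rank zero, the role of $K_0$ passes to the Cuntz semigroup; see the survey \cite{GP}. It classifies AI-algebras \cite{CE} and, in an augmented form, the inductive limits of one-dimensional noncommutative CW-complexes (NCCW-complexes) with trivial $K_1$ \cite{R12}. Neither result assumes simplicity. The \emph{range problem} asks which of the abstract Cuntz semigroups of \cite{CEI} come from a given class of $\Ca$-algebras, and much less is known about it. For stably finite algebras, there are answers in the AF case \cite{APT}, in the weakly unperforated case of real rank zero and stable rank one \cite{E90}, and in the simple $\mathcal{Z}$-stable case \cite{BPT,E96}. Moodie and Robert \cite{MR} described the cones of traces of AF-algebras. Vilalta \cite{V} characterized the Cuntz semigroups of AI-algebras by a local factorization condition, which refers to the building blocks. As far as we know, no intrinsic description has been given for a class of stably finite algebras with projections and unrestricted ideal lattices.

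Necessary conditions, on the other hand, are available. If $A$ has stable rank one, then $\Cu(A)$ satisfies (O5) and weak cancellation \cite{RW}, and Antoine, Perera, Robert and Thiel proved that it has Riesz interpolation \cite{APRT}. These conditions are not sufficient, even together with unperforation: the semigroup $\Lsc(S^2,\overline{\N})$ satisfies all of them, but it is not the Cuntz semigroup of a separable $\Ca$-algebra \cite{R13}. We show that they become sufficient once one works rationally. Let $\UHF$ denote the universal UHF-algebra.

\begin{thm*}[\ref{thm:main}]
For a nonzero $\Cu$-semigroup $S$ and $u\in S$, the following are equivalent.
\begin{itemize}
\item[(i)] $(S,u)\cong(\Cu(A),[1_A])$ for a separable, unital $\Ca$-algebra $A$ of stable rank one with $A\cong A\otimes\UHF$.
\item[(ii)] The same holds with $A$, in addition, a unital inductive limit of a sequence of one-dimensional NCCW-complexes.
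\item[(iii)] $S$ is countably based, $u$ is a compact order unit, and $S$ is unperforated, divisible, and satisfies (O5), weak cancellation and Riesz interpolation.
\end{itemize}
\end{thm*}

Shen's argument does not carry over. Riesz decompositions in a Cuntz semigroup hold only up to the relation $\ll$, and the errors cannot be discarded, since a compact element has to be recovered exactly from its pieces. Moreover, $S$ may force $K_1(A)\neq0$, so the building blocks must be allowed to have loops. This makes $\Cu$-morphisms from the blocks into $S$ hard to construct.

We get around this with the main idea of the Fra\"iss\'e theory of Cantier and Vilalta \cite{CV}. They replace metric estimates by \emph{finite-set comparison}, a notion from \cite{C22}, and obtain isomorphisms in $\Cu$ as limits of maps that agree on finite sets up to $\ll$. We apply this to maps that are only \emph{defined} on finite sets. To each finite list of $\ll$-relations in $S$ we attach an NCCW-complex in which these relations hold. We then show that the list can be enlarged so that the first complex maps into the second, and so that prescribed elements of its Cuntz semigroup are matched, up to $\ll$, by elements of $S$. This extension property replaces amalgamation, and it is proved by linear programming. Our blocks are those of Elliott and Thomsen \cite{ET}, and we move their representations by the usual monotone pairing of eigenvalues, as in \cite{Th}.

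The theorem has the following consequences.
\begin{itemize}
\item[(1)] For every separable $\Ca$-algebra $B$ of stable rank one, unital or not, $\Cu(B\otimes\UHF)$ is the Cuntz semigroup of a nuclear $\Ca$-algebra of stable rank one.
\item[(2)] The three known conditions suffice to realize the rationalization of a countably based $\Cu$-semigroup with a compact order unit.
\item[(3)] In particular, the rationalization of $\Lsc(X,\overline{\N})$ is realized for every compact metric space $X$, of any dimension.
\end{itemize}
We do not settle the range problem under the weaker assumption of $\mathcal{Z}$-stability, and our description in the non-unital case is not intrinsic. See Question~\ref{qst}.

\textbf{Organization of the paper.} \textbf{Section~\ref{sec:prelim}} fixes the axioms and the building blocks. In \textbf{Section~\ref{sec:pres}} we introduce presentations and prove the extension property (Proposition~\ref{prop:ext}). \textbf{Section~\ref{sec:range}} contains the passage to the limit, and \textbf{Section~\ref{sec:exa}} the applications.

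\section{Preliminaries on Cuntz semigroups and complexes}\label{sec:prelim}

We write $\Q_+$ for the nonnegative rationals. All polytopes are rational and are identified with their sets of rational points. Farkas' lemma and linear programming duality are used over $\Q$; see \cite[Chapter~7]{Sch}.

\begin{prg}[\textbf{$\Cu$-semigroups}]
We refer to \cite{APT} for the category $\Cu$ and the way-below relation $\ll$. A compact element $u$ of $S$ is an \emph{order unit} if $\sup_n nu$ is the largest element of $S$. An element is then \emph{bounded} if it lies below some $nu$. This is the case for every element that is way below another one.

We say that $S$ is \emph{countably based} if there is a countable set $B$ such that, whenever $s'\ll s$, some $x\in B$ satisfies $s'\ll x\ll s$. In such a semigroup every upward directed set has a supremum.

The functor $\Cu$ preserves inductive limits \cite{APT,CEI}. If $T=\varinjlim T_n$, with canonical maps $\iota_n$, then:
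\begin{itemize}
\item[(L1)] whenever $\alpha'\ll\alpha$ in $T$, there are $n$ and $f\in T_n$ with $\alpha'\ll\iota_n(f)\ll\alpha$;
\item[(L2)] if $f'\ll f$ and $\iota_n(f)\leq\iota_n(g)$, then the image of $f'$ lies below that of $g$ in some $T_l$.
\end{itemize}
\end{prg}

\begin{dfn}
A \emph{rational Riesz semigroup} is a countably based $\Cu$-semigroup $S$, with a compact order unit $u\neq0$, that satisfies the following.
\begin{itemize}
\item[(O5)] If $x'\ll x$, $y'\ll y$ and $x+y\leq z$, there is $v\geq y'$ with $x'+v\leq z\leq x+v$.
\item[(WC)] If $x+z\ll y+z$, then $x\ll y$.
\item[(RI)] If $x_1,x_2\leq y_1,y_2$, there is $z$ with $x_1,x_2\leq z\leq y_1,y_2$.
\item[(UD)] For each $n\geq1$, the map $x\mapsto nx$ is an order isomorphism of $S$.
\end{itemize}
\end{dfn}

Condition (UD) says that $S$ is unperforated and divisible. It defines $qx$ for $q\in\Q_+$, and $x\mapsto qx$ is an automorphism when $q>0$. By (WC), compact elements cancel from inequalities. We use (O5) only with $y=0$.

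\begin{lma}\label{lma:inf}
In a rational Riesz semigroup, any two elements have an infimum, and $b+(v_1\wedge v_2)=(b+v_1)\wedge(b+v_2)$.
\end{lma}
\begin{proof}
By (RI), the common lower bounds of two elements form a directed set, whose supremum is their infimum.

Let $a\ll(b+v_1)\wedge(b+v_2)$. Choose $b'\ll b''\ll b$ with $a\leq b'+v_j$ for $j=1,2$, and $n$ with $b''\leq nu$. By (O5), there is $e$ with $b'+e\leq nu\leq b''+e$. Both $nu$ and $a+e$ lie below both $nu+v_j$. Let $w$ be an interpolant, and use (O5) to write $w=nu+t$. Then $t\leq v_1\wedge v_2$, and
\[
a+nu\leq a+e+b''\leq nu+t+b.
\]
Thus $a\leq b+(v_1\wedge v_2)$. The other inequality is clear.
\end{proof}

For separable $\Ca$-algebras of stable rank one, this conclusion is due to \cite{APRT}.

\begin{prg}[\textbf{Complexes and profiles}]\label{prg:complex}
Let $V$ and $E$ be nonempty finite sets, and let $\Delta$ be the simplex of probability vectors on $V$. Given $p_e,q_e\in\Delta$ for $e\in E$, with common denominator $m$, let $C$ consist of the elements
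\[
(\lambda,(a_e)_e)\in\mathbb{C}^V\oplus C([0,1],M_m)^E
\]
such that $a_e(0)$ and $a_e(1)$ are the diagonal matrices listing each $\lambda_v$ exactly $mp_e(v)$ and $mq_e(v)$ times. This is a unital one-dimensional NCCW-complex, and it has stable rank one. We put $w_e=q_e-p_e$.

A \emph{profile} $f$ on $C$ consists of $f_V\in\Q_+^V$ and of lower semicontinuous functions $f_e\colon[0,1]\to\Q_+$, each with finitely many values, such that $f_e(0)=p_e\cdot f_V$ and $f_e(1)=q_e\cdot f_V$. By \cite[Sections~3 and~4]{APS}, the normalized rank identifies $\Cu(M_d(C))$ with the functions that satisfy these boundary conditions and are lower semicontinuous, with values in $\frac1d\overline{\N}$ on $V$ and in $\frac1{dm}\overline{\N}$ on the edges. Sums, order and suprema are pointwise. So bounded elements are profiles, and each profile has a multiple in $\Cu(C)$.

For profiles, we write $f\ll g$ if $lf\ll lg$ in $\Cu(C)$ for some $l\geq1$. By compactness of $[0,1]$, this holds if $f_V\leq g_V$ and, for each $e$, some rational constant lies between $f_e$ and $g_e$.

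For $\delta>0$, define $f^\delta$ by
\[
f^\delta_V=f_V,\qquad f^\delta_e(s)=\min\{f_e(s')\mid s'\in[0,1],\ |s'-s|\leq\delta\}.
\]
For small $\delta$ this is a profile, because $f_e$ has local minima at $0$ and $1$. One has $(f^\delta)^{\delta'}=f^{\delta+\delta'}$, and $f^\delta$ increases to $f$ as $\delta\to0$. Hence $f'\ll f$ implies $f'\leq f^\delta$ for small $\delta$.
\end{prg}

\begin{prg}[\textbf{Measures}]\label{prg:measure}
The spectrum of $C$ is $V\sqcup(E\times(0,1))$. A \emph{measure} will be a finitely supported probability measure on it with rational weights. Write $[e,s]$ for the point mass at $(e,s)$ when $0<s<1$, and set $[e,0]=p_e$ and $[e,1]=q_e$. We denote by $\mu(f)$ the integral of a profile $f$.

A unital representation $C\to M_k$ is determined up to unitary equivalence by the measure that assigns to each irreducible summand its share of the dimension. A unital $^*$-homomorphism $\psi\colon C\to M_k(C')$ into matrices over another complex therefore gives a measure $\mu$ at each point of the spectrum of $C'$. Let $\psi_*f$ be the profile with value $\mu(f)$ at that point. The map $\psi_*$ describes $\Cu(\psi)$ on normalized ranks, and it preserves sums, order and $\ll$.

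Given $N\geq1$, let $\Omega_N$ be the polytope of pairs $(h,Z)$, with $h\in\Delta$ and $Z=(Z_{e,k})_{e\in E,\,1\leq k\leq N}$, such that
\[
Z_{e,1}\geq\dots\geq Z_{e,N}\geq0\qquad\text{and}\qquad\textstyle\sum_eZ_{e,1}p_e\leq h.
\]
Such a pair defines the measure
\[
\mu(h,Z)=h+\sum_{e}\sum_{k=1}^NZ_{e,k}\big([e,\tfrac kN]-[e,\tfrac{k-1}N]\big),
\]
which depends affinely on $(h,Z)$. For $\varphi\in\Q^E$, let $Z+\varphi$ have entries $Z_{e,k}+\varphi_e$. The sum over $k$ telescopes, so that
\begin{equation}\label{eq:shift}
\mu(h,Z+\varphi)=\mu\big(h+\textstyle\sum_e\varphi_ew_e,\,Z\big).
\end{equation}
\end{prg}

In the language of \cite{CV}, part (iii) of the next lemma says that all the measures on the path compare on $\{f^\delta,f\}$.

\begin{lma}\label{lma:move}
Let $(h,Z),(h,Z')\in\Omega_N$ and $\sigma\in\Q_+^E$ satisfy $\sum_e\sigma_ep_e\leq h$ and $Z_{e,1},Z'_{e,1}\leq\sigma_e$. Assume that $Z_{e,k+2}\leq Z'_{e,k}$ and $Z'_{e,k+2}\leq Z_{e,k}$ for $1\leq k\leq N-2$, and put $\delta=2/N$. Then there are measures $(\mu_s)_{s\in[0,1]}$, from $\mu(h,Z)$ to $\mu(h,Z')$, such that:
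\begin{itemize}
\item[(i)] for every sufficiently divisible $k$, they are the measures of a continuous path of unital representations $C\to M_k$;
\item[(ii)] $\mu_s=h+\sum_e\int_0^{\sigma_e}([e,\pi^s_e(t)]-p_e)\,dt$ for some step functions $\pi^s_e$ with values in $[0,1]$;
\item[(iii)] $\mu_s(f^\delta)\leq\mu_{s'}(f)$ for all $s,s'$, whenever $f$ and $f^\delta$ are profiles.
\end{itemize}
We call such a path a \emph{move}.
\end{lma}
\begin{proof}
For $0<t\leq\sigma_e$, let $\pi^0_e(t)=\frac1N\#\{k\mid t\leq Z_{e,k}\}$, and define $\pi^1_e$ in the same way from $Z'$. By assumption, $|\pi^0_e-\pi^1_e|\leq\delta$. Put $\pi^s_e=(1-s)\pi^0_e+s\pi^1_e$, and define $\mu_s$ by (ii). This gives the required measures at $s=0$ and $s=1$.

Partition $(0,\sigma_e]$ into intervals $I$ of rational length on which $\pi^0_e$ and $\pi^1_e$ are constant. For (i), take the direct sum of $k(h-\sum_e\sigma_ep_e)(v)$ copies of the evaluation at each $v\in V$, and of $k|I|/m$ copies of $a\mapsto a_e(\pi^s_e(I))$ for each $e$ and $I$.

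Part (iii) follows from (ii), since $f^\delta$ and $f$ agree on $V$ and $f_e^\delta(\pi^s_e(t))\leq f_e(\pi^{s'}_e(t))$.
\end{proof}

\section{Finite presentations of Cuntz semigroups}\label{sec:pres}

Throughout this section, $(S,u)$ is a rational Riesz semigroup. Inequalities between tuples are meant entrywise.

\subsection{Presentations and their complexes}

\begin{dfn}
Let $X$ be a finite set of variables. A \emph{form} is an expression $a=a_0+\sum_{x\in X}a_xx$ with coefficients in $\Q_+$. It can be evaluated at $\xi\in\Q_+^X$, at tuples of profiles, and at $s\in S^X$, where the constant term is read as $a_0u$. In particular, $x(\xi)$ is the coordinate of $\xi$ at $x$.

A \emph{presentation} $P$ consists of $X$ and finitely many pairs of forms, called \emph{relations} and written $a\prec b$. With each condition required for all relations, we call
\begin{itemize}
\item a tuple $s\in S^X$ of bounded elements a \emph{solution} if $a(s)\ll b(s)$;
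\item a vector $\xi\in\Q_+^X$ a \emph{point} if $a(\xi)\leq b(\xi)$;
\item a pair $\xi\leq\eta$ in $\Q_+^X$ a \emph{box} if $a(\eta)\leq b(\xi)$.
\end{itemize}
\end{dfn}

Every $\zeta$ between the two ends of a box is a point, and $(\zeta,\zeta)$ is a box for every point $\zeta$.

Let $P^{(2)}$ have two variables $x^-,x^+$ for each $x\in X$, with the relations $x^-\prec x^+$ and $a(x^+)\prec b(x^-)$ for each relation $a\prec b$ of $P$. Its points are the boxes of $P$. If $\bar s$ solves $P$, then $(s,\bar s)$ solves $P^{(2)}$ for all sufficiently large $s\ll\bar s$.

\begin{lma}\label{lma:transfer}
Let $s$ be a solution of $P$. Then $P$ has a point. If $a,b$ are forms with no variable in common, and $a(\xi)\leq b(\xi)$ for all points $\xi$, then $a(s)\ll b(s)$.
\end{lma}
\begin{proof}
Consider the affine functions $b'-a'$, where $a',b'$ are forms with $a'(s)\ll b'(s)$. They make up a convex cone, which contains the coordinates, the constant $1$, and the functions that define the set of points. If $r$ lies in this cone, and $r=r_+-r_-$ is its decomposition according to the signs of the coefficients, then $r_-(s)\ll r_+(s)$ by (WC).

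If there were no point, Farkas' lemma would put $-1$ in the cone, giving $u\ll0$. So there is one, and Farkas' lemma shows that $b-a$ lies in the cone. To conclude, add the compact element $\min(a_0,b_0)u$ to both sides.
\end{proof}

\begin{prg}[\textbf{The complex of a chart}]\label{prg:chart}
A \emph{chart} is a presentation whose variables are bounded elements of $S$, which is solved by reading each variable as itself, and which has a relation $x\prec n$, with $n\in\N$, for each variable $x$.

The points of a chart $P$ form a nonempty polytope. Let $V$ be its set of extreme points, and for $h\in\Delta$ let $\Lambda h=\sum_vh(v)v$. Every point has the form $\Lambda h$. Let $E$ be the set of extreme points $(p_e,q_e,\alpha_e,\beta_e)$ of the polytope
\[
\mathcal{E}=\{(p,q,\alpha,\beta)\mid p,q\in\Delta,\ (\alpha,\beta)\text{ is a box},\ \alpha\leq\Lambda p\leq\beta,\ \alpha\leq\Lambda q\leq\beta\}.
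\]
We denote by $C(P)$ the complex defined by $V$, $E$ and the vectors $p_e,q_e$.

For each variable $x$, let $\theta(x)$ be the profile with value $x(v)$ at $v\in V$ and value $x(\beta_e)$ on $\{e\}\times(0,1)$. On the closed edge $e$ its values lie between $x(\alpha_e)$ and $x(\beta_e)$. As $(\alpha_e,\beta_e)$ is a box, the criterion of \ref{prg:complex} gives
\begin{equation}\label{eq:theta}
a(\theta)\ll b(\theta)\qquad\text{for every relation }a\prec b\text{ of }P.
\end{equation}
\end{prg}

\subsection{Dense extensions}

\begin{dfn}
An \emph{extension} of $P$ is obtained by adding variables and relations. It is \emph{dense} if, for every solution $\bar s$ of $P$ and every $s'\ll\bar s$, it has a solution whose restriction $\tilde s$ to the old variables satisfies $s'\ll\tilde s\leq\bar s$.

A \emph{margin} is a function on boxes of the form $U(\xi,\eta)=\min_j\,(c_j(\xi)-d_j(\eta))$, for finitely many forms $c_j,d_j$.
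\end{dfn}

A dense extension of a dense extension is dense. Boxes of an extension restrict to boxes of $P$, so whatever has been proved about boxes remains true after extending. We say that variables $t_0,\dots,t_L$ form a \emph{chain} if the relations $t_l\prec t_{l+1}$ are present.

\begin{lma}\label{lma:dense}
Let $U_1,\dots,U_r$ be nonnegative margins, and let $L\geq1$. Suppose that finitely many forms $a_i,b_i$ and numbers $\gamma_{i,k}\in\Q_+$ satisfy
\[
a_i(\eta)\leq b_i(\xi)+\textstyle\sum_k\gamma_{i,k}U_k(\xi,\eta)
\]
on all boxes of $P$. Then $P$ has a dense extension, with new chains $t_{k,0},\dots,t_{k,L}$ for $k=1,\dots,r$, whose boxes satisfy
\[
t_{k,L}(\eta)\leq U_k(\xi,\eta)\qquad\text{and}\qquad a_i(\eta)\leq b_i(\xi)+\textstyle\sum_k\gamma_{i,k}t_{k,0}(\xi).
\]
\end{lma}
\begin{proof}
Write $U_k=\min_j(c_{k,j}(\xi)-d_{k,j}(\eta))$. We add the chains and the relations
\[
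t_{k,L}+d_{k,j}\prec c_{k,j},\qquad a_i\prec b_i+\textstyle\sum_k\gamma_{i,k}t_{k,0}.
\]
Only density needs proof. Given $s'\ll\bar s$, choose $s'\ll s\ll\tilde s\ll\bar s$ such that $(s,\bar s)$ solves $P^{(2)}$. Then $\tilde s$ solves $P$. Lemma~\ref{lma:transfer}, applied to $P^{(2)}$, gives $d_{k,j}(\bar s)\ll c_{k,j}(s)$. For every choice of indices $j(k)$ it also gives
\[
a_i(\bar s)+\textstyle\sum_k\gamma_{i,k}d_{k,j(k)}(\bar s)\ll b_i(s)+\sum_k\gamma_{i,k}c_{k,j(k)}(s).
\]
By (O5), there are $v_{k,j}\in S$ with
\[
d_{k,j}(\tilde s)+v_{k,j}\leq c_{k,j}(s)\leq d_{k,j}(\bar s)+v_{k,j}.
\]
Now (WC) yields $a_i(\bar s)\leq b_i(s)+\sum_k\gamma_{i,k}v_{k,j(k)}$. Put $v_k=\bigwedge_jv_{k,j}$. Using Lemma~\ref{lma:inf} for one $k$ at a time, we get
\[
a_i(\tilde s)\ll a_i(\bar s)\leq b_i(\tilde s)+\textstyle\sum_k\gamma_{i,k}v_k.
\]
Moreover, $v_k+d_{k,j}(\tilde s)\leq c_{k,j}(s)\ll c_{k,j}(\tilde s)$. Give $t_{k,L}$ the value $v_k$, give $t_{k,0}$ a sufficiently large value way below $v_k$, and interpolate to fill in the chain.
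\end{proof}

\begin{prg}[\textbf{Constraints}]
Let $\Omega$ be a polytope. A \emph{constraint} is an expression $a\leq b+\ell$, where $a,b$ are forms and $\ell$ is a rational affine function on $\Omega$. We allow ourselves to write $\ell$ on either side. For a finite family $M$ of constraints and $\xi,\eta\in\Q_+^X$, put
\[
M(\xi,\eta)=\{\omega\in\Omega\mid a(\eta)\leq b(\xi)+\ell(\omega)\text{ for all the constraints}\}.
\]
If $\xi\leq\zeta\leq\eta$, then $M(\xi,\eta)\subseteq M(\zeta,\zeta)\subseteq M(\eta,\xi)$. Thus, on a box, $M(\xi,\eta)$ is the strictest reading of the constraints and $M(\eta,\xi)$ is the weakest. We call $M$ \emph{consistent} if $M(\xi,\eta)\neq\emptyset$ for every box.

If $M$ is consistent and $g$ is a rational affine function on $\Omega$, then
\begin{equation}\label{eq:LP}
(\xi,\eta)\longmapsto\max\{g(\omega)\mid\omega\in M(\xi,\eta)\}\quad\text{is a margin.}
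\end{equation}
Indeed, the feasible set of the dual linear program does not depend on the box, and the optimum is attained at one of its finitely many vertices. At each vertex, the dual objective is a constant plus a nonnegative combination of the functions $b(\xi)-a(\eta)$.
\end{prg}

\begin{lma}\label{lma:pin}
Let $M$ be consistent, let $g\geq0$ be rational and affine on $\Omega$, and let $L\geq1$. Then there is a dense extension, with a new chain $y_0,\dots,y_L$, whose boxes satisfy
\[
\min_{M(\xi,\eta)}g\ \leq\ y_0(\xi)\qquad\text{and}\qquad y_L(\eta)\ \leq\ \max_{M(\xi,\eta)}g.
\]
\end{lma}
\begin{proof}
By \eqref{eq:LP}, the maximum is a nonnegative margin $U$, and the minimum has the form $\max_i(a_i(\eta)-b_i(\xi))$. Since $a_i(\eta)\leq b_i(\xi)+U(\xi,\eta)$, Lemma~\ref{lma:dense} applies.
\end{proof}

\subsection{The extension property}

To map $C(P)$ into matrices over $C(P')$, we must choose a measure on $C(P)$ at each vertex of $C(P')$ and join these choices along the edges. The plan is to constrain the measures so tightly that any two admissible ones are joined by two moves. To this end we spread a little mass along the edges of $C(P)$, and we make the remaining freedom at the vertices small compared with that mass.

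\begin{prop}\label{prop:ext}
Let $P$ be a chart. For each of its variables $x$, let $x^\flat\ll x$ be an element of $S$, and let $F$ be a finite set of pairs $f'\ll f$ of profiles on $C(P)$. Then there is a chart $P_0$, containing all $x$ and $x^\flat$, with the following property.

For every chart $P'$ extending $P_0$, with profiles $\theta'$, there are $k\geq1$ and a unital $^*$-homomorphism $\psi\colon C(P)\to M_k(C(P'))$ such that:
\begin{itemize}
\item[(i)] $\theta'(x^\flat)\leq\psi_*\theta(x)\leq\theta'(x)$ for each variable $x$ of $P$;
\item[(ii)] for each pair in $F$, there are elements $y_0\ll y_1\ll y_2$ of $S$, all variables of $P'$, with $\psi_*f'\leq\theta'(y_0)$ and $\theta'(y_2)\leq\psi_*f$.
\end{itemize}
\end{prop}
\begin{proof}
We use the notation of \ref{prg:chart} for $P$, and put
\[
r_e^+=\beta_e-\Lambda p_e\geq0,\qquad r_e^-=\Lambda p_e-\alpha_e\geq0.
\]
Choose $N$ so large that, with $\delta=2/N$, each pair in $F$ has $f^{6\delta}$ a profile and $f'\leq f^{6\delta}$.

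We also fix a finite set $\mathcal{C}\subseteq\Q_+^V$ such that, for all $h,h'\in\Delta$ and $\epsilon\in\Q_+^E$:
\begin{itemize}
\item[(Z)] if $|c\cdot(h'-h)|\leq\sum_e|c\cdot w_e|\,\epsilon_e$ for all $c\in\mathcal{C}$, then $h'-h=\sum_e\varphi_ew_e$ for some $\varphi\in\Q^E$ with $|\varphi_e|\leq\epsilon_e$.
\end{itemize}
To find it, cover $\Q^V$ by the finitely many polyhedral cones on which each $c\cdot w_e$ has a fixed weak sign, and take generators of these cones. The hypothesis of (Z) then extends to all $c\in\Q^V$. Its right-hand side is the support function of the polytope $\sum_e[-\epsilon_e,\epsilon_e]w_e$, so the conclusion follows. Adding a constant vector to $c$ changes neither side, so we may assume that $c\geq0$.

Starting from $P^{(2)}$, we now perform finitely many dense extensions. In Steps 1--5, $(\xi,\eta)$ denotes a box of the current presentation. We write $x^\pm$ also for the tuples of variables of $P^{(2)}$.

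\textbf{Step 1.} Let $M_0$ be the family of constraints $x^-\leq\Lambda h\leq x^+$ on $h\in\Delta$. The pair $(\alpha,\beta)=(x^-(\eta),x^+(\xi))$ is a box of $P$, and
\[
M_0(\xi,\eta)=\{h\in\Delta\mid\alpha\leq\Lambda h\leq\beta\}.
\]
Since $\alpha$ is a point of $P$, the family $M_0$ is consistent.

\textbf{Step 2.} Put $L=2(N+1)|E|$. For each $c\in\mathcal{C}$ in turn, apply Lemma~\ref{lma:pin} to the current family of constraints and to $h\mapsto c\cdot h$, to obtain a chain $y_0,\dots,y_{2L+1}$. Define the forms
\[
y_c^-=\frac1L\sum_{j=1}^Ly_{2j-1},\qquad y_c^+=\frac1L\sum_{j=1}^Ly_{2j},
\]
and add the constraints $y_c^-\leq c\cdot h\leq y_c^+$.

This preserves consistency, because $y_c^-(\eta)\leq y_c^+(\xi)$ and both numbers lie between the minimum and the maximum in Lemma~\ref{lma:pin}. Adding the inequalities $y_{2j}(\eta)\leq y_{2j+1}(\xi)$ for $j=0,\dots,L$, we obtain
\begin{equation}\label{eq:narrow}
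L\big(y_c^+(\eta)-y_c^-(\xi)\big)\leq y_{2L+1}(\xi)-y_0(\eta)\leq\max_{h,h'\in M_0(\xi,\eta)}c\cdot(h'-h).
\end{equation}
Let $M_1$ be the consistent family obtained after treating all of $\mathcal{C}$.

\textbf{Step 3.} For $e\in E$, let $U_e(\xi,\eta)$ be the largest $\lambda\geq0$ for which some $h\in M_1(\xi,\eta)$ satisfies
\begin{equation}\label{eq:source}
\lambda p_e\leq h,\qquad \Lambda h+\lambda r_e^+\leq x^+(\xi),\qquad x^-(\eta)+\lambda r_e^-\leq\Lambda h.
\end{equation}
The value $\lambda=0$ is always possible. By \eqref{eq:LP}, applied on the polytope of pairs $(h,\lambda)$ with $0\leq\lambda p_e\leq h$, the function $U_e$ is a nonnegative margin.

Fix $h_1\in M_1(\xi,\eta)$, and let $h\in M_0(\xi,\eta)$. With $(\alpha,\beta)$ as in Step~1, the quadruple $(h_1,h,\alpha,\beta)$ lies in $\mathcal{E}$. It is therefore a convex combination of the extreme points, with weights $\lambda_e$ say, and
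\[
h_1=\sum_e\lambda_ep_e,\quad \beta-\Lambda h_1=\sum_e\lambda_er_e^+,\quad \Lambda h_1-\alpha=\sum_e\lambda_er_e^-,\quad h-h_1=\sum_e\lambda_ew_e.
\]
The first three sums have nonnegative terms, so $\lambda_e\leq U_e(\xi,\eta)$. The last one, together with \eqref{eq:narrow}, gives
\[
Ly_c^+(\eta)\leq Ly_c^-(\xi)+2\textstyle\sum_e|c\cdot w_e|\,U_e(\xi,\eta)\qquad(c\in\mathcal{C}).
\]
Apply Lemma~\ref{lma:dense} to these inequalities, to obtain chains $t_{e,0},\dots,t_{e,N+1}$. Define the forms
\[
z_{e,k}=\frac{N+1-k}{(N+1)|E|}\,t_{e,N+1-k}\quad(0\leq k\leq N+1),\qquad \epsilon_e=\frac{t_{e,0}}{(N+1)|E|}.
\]
Then $|E|\,z_{e,0}(\eta)\leq U_e(\xi,\eta)$, and
\begin{align}
z_{e,k+1}(\eta)+\epsilon_e(\eta)&\leq z_{e,k}(\xi)&&(0\leq k\leq N),\label{eq:cells}\\
y_c^+(\eta)-y_c^-(\xi)&\leq\textstyle\sum_e|c\cdot w_e|\,\epsilon_e(\xi)&&(c\in\mathcal{C}).\label{eq:flux}
\end{align}

\textbf{Step 4.} Let $M$ be the following family of constraints on $(h,Z)\in\Omega_N$:
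\begin{itemize}
\item[(M1)] $y_c^-\leq c\cdot h\leq y_c^+$ for $c\in\mathcal{C}$;
\item[(M2)] $z_{e,k+1}\leq Z_{e,k}\leq z_{e,k}$ for $e\in E$ and $1\leq k\leq N$;
\item[(M3)] $\sum_ez_{e,0}p_e\leq h$, \ $\Lambda h+\sum_ez_{e,0}r_e^+\leq x^+$ \ and \ $x^-+\sum_ez_{e,0}r_e^-\leq\Lambda h$.
\end{itemize}
This family is consistent. Indeed, for each $e$ there is $h_e\in M_1(\xi,\eta)$ satisfying \eqref{eq:source} with $\lambda=|E|\,z_{e,0}(\eta)$. Take $h$ to be the average of the $h_e$, and $Z_{e,k}=z_{e,k}(\xi)$.

\textbf{Claim.} Let $\omega,\omega'\in M(\eta,\xi)$. Then $\mu(\omega)$ and $\mu(\omega')$ are joined by two consecutive moves, and every measure $\mu$ on these moves satisfies:
\begin{itemize}
\item[(a)] $x^-(\xi)\leq\mu(\theta(x))\leq x^+(\eta)$ for each variable $x$ of $P$;
\item[(b)] $\mu(g^{3\delta})\leq\nu(g)$ and $\nu(g^{3\delta})\leq\mu(g)$, whenever $\nu=\mu(\omega'')$ with $\omega''\in M(\eta,\xi)$, and $g$ and $g^{3\delta}$ are profiles.
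\end{itemize}

\emph{Proof of the Claim.} Write $\omega=(h,Z)$ and $\omega'=(h',Z')$. By (M1), \eqref{eq:flux} and (Z), we have $h'-h=\sum_e\varphi_ew_e$ with $|\varphi_e|\leq\epsilon_e(\xi)$. Let $\varphi^+,\varphi^-$ be the positive and negative parts of $\varphi$. Then \eqref{eq:shift} gives
\[
\mu(h,Z+\varphi^+)=\mu(h',Z+\varphi^-).
\]
By (M2) and \eqref{eq:cells}, the $(e,k)$-entry of each of $Z$, $Z+\varphi^\pm$ and $Z'$ lies between $z_{e,k+1}(\xi)$ and $z_{e,k-1}(\xi)$. Put $\sigma_e=z_{e,0}(\xi)$. By (M3), the vector $\sum_e\sigma_ep_e$ lies below both $h$ and $h'$. So Lemma~\ref{lma:move} provides a move from $\mu(h,Z)$ to $\mu(h,Z+\varphi^+)$, and a move from $\mu(h',Z+\varphi^-)$ to $\mu(h',Z')$.

On the closed edge $e$, the profile $\theta(x)$ lies between $x(\alpha_e)$ and $x(\beta_e)$. For $\mu$ on the first move, Lemma~\ref{lma:move}(ii) therefore gives
\[
x\big(\Lambda h-\textstyle\sum_e\sigma_er_e^-\big)\leq\mu(\theta(x))\leq x\big(\Lambda h+\sum_e\sigma_er_e^+\big).
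\]
The same holds on the second move with $h'$ in place of $h$, and (a) follows from (M3). Finally, $\mu$ lies on a move ending at $\mu(\omega)$ or $\mu(\omega')$, and that measure is joined to $\nu$ by two more moves. Three applications of Lemma~\ref{lma:move}(iii) give (b). This proves the Claim.

\textbf{Step 5.} For each pair in $F$, apply Lemma~\ref{lma:pin} to $M$ and to the function $\omega\mapsto\mu(\omega)(f^{3\delta})$, to obtain a chain $y_0,y_1,y_2$. Since $M(\xi,\eta)\subseteq M(\eta,\xi)$, there are measures $\nu,\nu'$ as in (b) with $\nu(f^{3\delta})\leq y_0(\xi)$ and $y_2(\eta)\leq\nu'(f^{3\delta})$. Hence every $\mu$ as in the Claim satisfies
\begin{equation}\label{eq:sandwich}
\mu(f')\leq\mu(f^{6\delta})\leq y_0(\xi)\qquad\text{and}\qquad y_2(\eta)\leq\mu(f).
\end{equation}

Let $Q$ be the presentation reached at this stage. The presentation $P^{(2)}$ has a solution with $x^\flat\ll x^-\ll x^+\ll x$ for all $x$. By density, so does $Q$. We identify each variable of $Q$ with its value in this solution. Let $P_0$ be a chart that contains these elements, all $x$ and $x^\flat$, the relations of $Q$, and the relations $x^\flat\prec x^-$ and $x^+\prec x$.

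\textbf{Step 6.} Let $P'$ be a chart extending $P_0$, with barycentre map $\Lambda'$. Each of its boxes induces a box of $Q$. For each vertex $v'$ of $C(P')$, choose $\omega_{v'}\in M(v',v')$.

Let $(p,q,\xi,\eta)$ be an edge of $C(P')$. By convexity,
\[
\omega=\textstyle\sum_{v'}p(v')\,\omega_{v'}\in M(\Lambda'p,\Lambda'p)\subseteq M(\eta,\xi),
\]
and likewise $\omega'=\sum_{v'}q(v')\,\omega_{v'}\in M(\eta,\xi)$. Join $\mu(\omega)$ to $\mu(\omega')$ as in the Claim.

Take $k$ divisible enough for the finitely many measures and moves chosen, and let $\psi$ be given at $v'$ by a representation $C(P)\to M_k$ with measure $\mu(\omega_{v'})$. The boundary conditions of $C(P')$ then prescribe representations at the two ends of the edge above. Their measures are $\mu(\omega)$ and $\mu(\omega')$. Representations of equal dimension and equal measure are unitarily equivalent, and unitary groups are connected. So Lemma~\ref{lma:move}(i) joins the two prescribed representations by a continuous path whose measures all lie on the two moves. Doing this for every edge defines $\psi$.

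On the edge above, $\theta'(y)$ lies between $y(\xi)$ and $y(\eta)$ for each variable $y$. By (a) and the last relations added to $P_0$, the measures $\mu$ along this edge satisfy
\[
x^\flat(\eta)\leq x^-(\xi)\leq\mu(\theta(x))\leq x^+(\eta)\leq x(\xi).
\]
This gives (i) on the edge, and \eqref{eq:sandwich} gives (ii) there. At a vertex $v'$, the same argument applies to the box $(v',v')$, with $\omega=\omega'=\omega_{v'}$.
\end{proof}

\section{The range of the Cuntz semigroup}\label{sec:range}

\begin{thm}\label{thm:main}
For a nonzero $\Cu$-semigroup $S$ and $u\in S$, the following are equivalent.
\begin{itemize}
\item[(i)] $(S,u)\cong(\Cu(A),[1_A])$ for a separable, unital $\Ca$-algebra $A$ of stable rank one with $A\cong A\otimes\UHF$.
\item[(ii)] The same holds with $A$, in addition, a unital inductive limit of a sequence of one-dimensional NCCW-complexes.
\item[(iii)] $(S,u)$ is a rational Riesz semigroup.
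\end{itemize}
\end{thm}
\begin{proof}
Clearly (ii) implies (i). Assume (i). Then $\Cu(A)$ is countably based, has the compact order unit $[1_A]$, and satisfies (O5) \cite[Chapter~4]{APT}. Stable rank one gives (WC) \cite[Theorem~4.3]{RW} and (RI) \cite[Theorem~3.5]{APRT}. The map $a\mapsto a\otimes1_n$ from $A\otimes\UHF$ to $A\otimes\UHF\otimes M_n$ is approximately unitarily equivalent to an isomorphism, which gives (UD). It remains to show that (iii) implies (ii).

[Construction] Fix a countable basis of $S$ consisting of bounded elements. We define inductively charts $P_n$, with variables $X_n\subseteq X_{n+1}$ and profiles $\theta_n$, and unital $^*$-homomorphisms $\psi_n\colon C_n\to M_{k_n}(C_{n+1})$, where $C_n=C(P_n)$. We require that $X_n$ contain $u$ and the first $n$ basis elements. We also require that $P_n$ contain every relation that holds in $S$ and has coefficients in $\{0,1,2\}$.

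Put $d_1=1$, $d_{n+1}=d_nk_n$ and $A_n=M_{d_n}(C_n)\otimes M_{n!}$. Write $\psi_{n,l}$ for the composite map from profiles on $C_n$ to profiles on $C_l$. Once $P_n$ is defined, we enumerate the pairs $f'\ll f$ in a countable basis of $\Cu(A_n)$ consisting of bounded elements.

To pass from $n$ to $n+1$, choose for each $x\in X_n$ an element $x^\flat\ll x$ such that $x'\ll x^\flat$ for all $x'\in X_n$ with $x'\ll x$. Let $F$ consist of the images under $\psi_{j,n}$ of the first $n$ pairs of $\Cu(A_j)$, for all $j\leq n$. Apply Proposition~\ref{prop:ext}, and take for $P_{n+1}$ a chart that extends the one it provides and meets the requirements above. The proposition then gives $\psi_n$.

Let $A=\varinjlim A_n$, with connecting maps given by $\psi_n$ and by unital embeddings $M_{n!}\to M_{(n+1)!}$. Then $A\cong(\varinjlim M_{d_n}(C_n))\otimes\UHF$ is separable and unital, has stable rank one, and absorbs $\UHF$. Since $\Cu(A)$ satisfies (UD), the canonical map $\iota_n\colon\Cu(A_n)\to\Cu(A)$ is defined on all profiles by $\iota_n(f)=\frac1l\iota_n(lf)$. It preserves sums, order and $\ll$, and (L2) holds for profiles.

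[The limit map] By Proposition~\ref{prop:ext}(i),
\begin{equation}\label{eq:up}
\psi_{n,l}\theta_n(x)\leq\theta_l(x)\qquad(x\in X_n,\ l\geq n).
\end{equation}
We also have
\begin{equation}\label{eq:down}
\theta_l(x')\leq\psi_{n,l}\theta_n(x)\qquad(x'\ll x\text{ in }X_n,\ l\geq n).
\end{equation}
For $l=n$ this follows from \eqref{eq:theta}. For $l>n$, use induction on $l-n$, applied to the pair $x'\ll x^\flat$ in $X_{n+1}$, together with $\theta_{n+1}(x^\flat)\leq\psi_{n,n+1}\theta_n(x)$.

These two inequalities say that the partially defined maps $\iota_n\theta_n$ form a Cauchy sequence for finite-set comparison. We construct its limit as in \cite[Section~3]{CV}. For $x\in B:=\bigcup_nX_n$, put $\Theta_0(x)=\sup_n\iota_n\theta_n(x)$. This sequence is increasing by \eqref{eq:up}, and \eqref{eq:down} gives
\begin{equation}\label{eq:cauchy}
\Theta_0(x')\leq\iota_n\theta_n(x)\leq\Theta_0(x)\qquad(x'\ll x\text{ in }X_n).
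\end{equation}
For $s\in S$, choose a $\ll$-increasing sequence $(x_j)_j$ in $B$ with supremum $s$, and put $\Theta(s)=\sup_j\Theta_0(x_j)$. By \eqref{eq:cauchy}, the map $\Theta\colon S\to\Cu(A)$ is well defined and order-preserving, and
\[
\Theta_0(x)\leq\Theta(s)\leq\Theta_0(y)\qquad\text{whenever }x,y\in B\text{ and }x\ll s\leq y.
\]
For $x,y,z\in B$, it follows from \eqref{eq:theta} that $x+y\ll z$ implies $\Theta_0(x)+\Theta_0(y)\leq\Theta_0(z)$, and that $z\ll x+y$ implies the reverse inequality. Hence $\Theta$ is additive. The relations $u\prec1$ and $1\prec u$ give $\Theta(u)=[1_A]$.

[Order-embedding] Suppose that $\Theta(s)\leq\Theta(t)$, and let $x\in B$ with $x\ll s$. Choose $n$ and elements $x\ll x_1\ll x_2\ll x_3\ll s$ in $X_n$. Then
\[
\iota_n\theta_n(x_2)\ll\iota_n\theta_n(x_3)\leq\Theta(s)\leq\Theta(t).
\]
So $\iota_n\theta_n(x_2)\leq\iota_j\theta_j(y)$ for some $j\geq n$ and some $y\in X_j$ with $y\ll t$. By \eqref{eq:down}, (L2) and \eqref{eq:up}, there is $l\geq j$ such that
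\[
\theta_l(x)\leq\psi_{n,l}\theta_n(x_1)\leq\psi_{j,l}\theta_j(y)\leq\theta_l(y).
\]
Evaluating at the vertices of $C_l$ shows that $x(\xi)\leq y(\xi)$ for every point $\xi$ of $P_l$. By Lemma~\ref{lma:transfer}, either $x=y$ or $x\ll y$. Thus $x\leq t$, and we conclude that $s\leq t$.

[Surjectivity] Let $\alpha'\ll\alpha$ in $\Cu(A)$. By (L1), one of the enumerated pairs $f'\ll f$, in $\Cu(A_j)$ say, satisfies $\alpha'\leq\iota_j(f')$ and $\iota_j(f)\leq\alpha$. Its image belongs to $F$ at some stage $n$. Proposition~\ref{prop:ext}(ii) and \eqref{eq:cauchy} give $y_0\ll y_1\ll y_2$ in $X_{n+1}$ with
\[
\alpha'\leq\iota_{n+1}\theta_{n+1}(y_0)\leq\Theta(y_1)\leq\Theta_0(y_1)\leq\iota_{n+1}\theta_{n+1}(y_2)\leq\alpha.
\]
Now write an arbitrary $\alpha$ as the supremum of a $\ll$-increasing sequence $(\alpha_i)_i$, and choose $s_i\in S$ with $\alpha_i\leq\Theta(s_i)\leq\alpha_{i+1}$. The sequence $(s_i)_i$ is increasing, because $\Theta$ is an order-embedding. Let $s$ be its supremum. Then $\Theta(s)\geq\alpha$. Every $x\in B$ with $x\ll s$ satisfies $x\ll s_i$ for some $i$, so that $\Theta_0(x)\leq\alpha$. Hence $\Theta(s)=\alpha$.

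Thus $\Theta$ is an additive order isomorphism, and so an isomorphism in $\Cu$.
\end{proof}

\section{Examples and applications}\label{sec:exa}

We first remove the unit. Recall that the ideals of $\Cu(A)$ are exactly the semigroups $\Cu(I)$, for closed ideals $I$ of $A$ \cite[Section~5.1]{APT}.

\begin{cor}
A $\Cu$-semigroup comes from a separable $\UHF$-stable $\Ca$-algebra of stable rank one if and only if it is isomorphic to an ideal of a rational Riesz semigroup. In that case the algebra can be chosen nuclear.

In particular, if $B$ is separable and has stable rank one, then $\Cu(B\otimes\UHF)\cong\Cu(I)$ for a separable, nuclear $\Ca$-algebra $I$ of stable rank one.
\end{cor}
\begin{proof}
If $B$ is separable and has stable rank one, then $\Cu(B\otimes\UHF)$ is an ideal of $\Cu(\widetilde B\otimes\UHF)$, which is a rational Riesz semigroup by Theorem~\ref{thm:main}. Conversely, an ideal of a rational Riesz semigroup is isomorphic to $\Cu(I)$ for an ideal $I$ of an algebra as in Theorem~\ref{thm:main}(ii). Nuclearity, stable rank one and $\UHF$-stability all pass to ideals.
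\end{proof}

The \emph{rationalization} $S_\Q$ of a $\Cu$-semigroup $S$ is the limit of the sequence $S\xrightarrow{2}S\xrightarrow{3}S\xrightarrow{4}\cdots$. For instance, $\Cu(A)_\Q\cong\Cu(A\otimes\UHF)$.

\begin{cor}\label{cor:rat}
Let $S$ be a nonzero, countably based $\Cu$-semigroup with a compact order unit, which satisfies (O5), (WC) and (RI). Then $S_\Q$ is the Cuntz semigroup of a unital inductive limit of one-dimensional NCCW-complexes.
\end{cor}
\begin{proof}
The limit is countably based, has a nonzero compact order unit, and satisfies (UD). Conditions (O5) and (WC) pass to inductive limits \cite[Chapter~4]{APT}. Given $y_1,y_2\in S_\Q$, consider the elements that are way below some common lower bound of $y_1$ and $y_2$. By (L1), (L2) and interpolation at a finite stage, they form a directed set. Its supremum is $y_1\wedge y_2$, so (RI) holds. Now apply Theorem~\ref{thm:main}.
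\end{proof}

\begin{exa}
Let $X$ be a nonempty compact metric space, and let $S=\Lsc(X,\overline{\N})$. Here $f\ll g$ exactly when $f$ is bounded and its upper semicontinuous envelope $\bar f$ satisfies $\bar f\leq g$. Condition (RI) holds because $S$ is a lattice. For (O5), take $v=z-\overline{x'}$. Condition (WC) follows from $\bar f+h\leq\overline{f+h}$.

By Corollary~\ref{cor:rat}, $S_\Q$ is the Cuntz semigroup of an inductive limit of one-dimensional NCCW-complexes, whatever the dimension of $X$. For $X=S^2$, the semigroup $S$ itself does not come from any separable $\Ca$-algebra \cite{R13}. So divisibility cannot be dropped from condition (iii) of the theorem.
\end{exa}

Our proof uses divisibility throughout, and it uses the unit to make the vectors in $\mathcal{C}$ nonnegative. This leaves two problems open.

\begin{qst}\label{qst}
(i) Does the theorem hold with $\mathcal{Z}$ in place of $\UHF$ in (i), and with almost unperforation and almost divisibility in place of (UD) in (iii)? Torsion in $K_0$ would require building blocks other than those in (ii).

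(ii) Let $S$ be a countably based $\Cu$-semigroup satisfying (O5), (WC), (UD) and the conclusion of Lemma~\ref{lma:inf}. Is $S$ an ideal of a rational Riesz semigroup?
\end{qst}

\end{document}
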